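\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{mathpazo}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\poly}{\operatorname{poly}}

\title{Multivariate Polynomial Evaluation Codes\\ Approaching the Singleton Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

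\begin{document}
\maketitle

\begin{abstract}
Evaluating the $m$-variate polynomials of degree at most $d$ on a set $S\subseteq\F_q^m$ gives a linear code. Kopparty, Kumar and Sha constructed explicit sets for which the rate $R$ and the relative distance $\delta$ satisfy $R^{1/m}+\delta^{1/m}\ge 1$. They asked for explicit codes with $R,\delta=\Omega(1)$ when $m$ and $d$ both grow, and for explicit, efficiently decodable codes with the optimal tradeoff $R+\delta=1-o(1)$.

We answer the first question, and we answer the second for every $m\ge3$. Over any field of size at least $4d|S|$, we construct in deterministic polynomial time a set with $\delta\ge 1-(1+o(1))R$, where the $o(1)$ tends to zero with $1/(m+d)$. The code is a subcode of a generalized Reed--Solomon code of almost the same dimension, so it inherits Reed--Solomon decoders. The main step is an algorithm that finds a rational curve of almost the least possible degree lying on no hypersurface of degree $d$.

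For constant $m\ge 3$ and fixed characteristic, we reach $R+\delta\ge1-\epsilon$ over fields of the optimal size $O(d)$. For arbitrary $m\ge3$, we reach $R+2\delta\ge1-\epsilon$ over fields of size $O(d^2)$. For $m=2$ our results are weaker: $\delta\ge1-\sqrt R-o(1)$ over fields of size $O(d)$, and the exact Singleton bound over exponentially large fields. All these codes have polynomial time decoders.
\end{abstract}

\tableofcontents

\section{Introduction}

Codes built from low degree polynomials are used throughout coding theory and complexity theory, in large part because their codewords can be multiplied. Once the number of variables and the degree are fixed, the only thing left to design is the set of evaluation points. For a set $S\subseteq\F_q^m$ of size $n$, let
\[
E_{m,d,S}=\left\{(f(\mathbf x))_{\mathbf x\in S}\ :\ f\in\F_q[X_1,\dots,X_m],\ \deg f\le d\right\},
\]
where $\deg$ is the total degree. The message space has dimension $k=\binom{m+d}{m}$, so the rate is $R=k/n$. The relative distance $\delta$ is the least fraction of $S$ on which a nonzero message is nonzero. The Singleton bound says that $R+\delta\le 1+1/n$.

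For $m=1$ every $S$ meets this bound, and we get Reed--Solomon codes. For $m\ge2$ the choice of $S$ matters a great deal. Product sets give Reed--Muller codes, which have $R\approx(1-\delta)^m/m!$ for large $d$. Kopparty, Kumar and Sha~\cite{KKS} showed that the rate can be brought close to $1$. Their CAP and GAP codes are efficiently decodable and satisfy
\begin{equation}\label{eq:kks}
R^{1/m}+\delta^{1/m}\ge 1 .
\end{equation}
At rate $1-\epsilon$ this guarantees distance about $(\epsilon/m)^m$, whereas a random set achieves $R+\delta=1-o(1)$ once $q=\omega(d)$. They posed two problems. The first is to find explicit codes with $R,\delta=\Omega(1)$ when $m$ and $d$ are both large. The second is to match the random tradeoff with an explicit, efficiently decodable code; they point out that this is open even for $m=2$.

\subsection{Our results}

We call a set \emph{explicit} if a deterministic algorithm lists it in time $\poly(n,\log q)$. Our main result solves the first problem, and solves the second for all $m\ge3$.

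\medskip\noindent
{\bf Theorem A (Informal):} {\em For all $m\ge3$, $d\ge 1$, $n\ge k$ and $q\ge4dn$ with $m+d$ large, there is an explicit $S\subseteq\F_q^m$ of size $n$ with
\[
\delta\ \ge\ 1-\left(1+O\big((m+d)^{-1/12}\big)\right)R .
\]
The code is a subcode of a generalized Reed--Solomon code with this same distance guarantee (see Theorem~\ref{thm:main}).}
\medskip

No relation between $m$ and $d$ is assumed, and the characteristic is arbitrary. For any fixed $R<1$, Reed--Solomon decoders correct these codes beyond half their minimum distance, and over prime fields of polynomial size they list decode them up to capacity (Remark~\ref{rem:list}). At low rate, Theorem A gives a set of size $(1+o(1))k/\epsilon$ on which every nonzero polynomial of degree at most $d$ vanishes with probability at most $\epsilon$. This size is optimal up to the factor $1+o(1)$.

The field in Theorem A is slightly larger than a Reed--Solomon code of length $n$ needs. A product of $d$ factors of the form $X_1-a$ shows that $\delta\le1-d/q$ for $d\le q$, so the best one can hope for is $q=O(d)$. We achieve this for constant $m$, the regime that~\cite{KKS} focuses on.

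\medskip\noindent
{\bf Theorem B (Informal):} {\em Fix $m\ge3$, a characteristic, a rate $R$ and $\epsilon>0$. Over every field of that characteristic with size at least $Cd$, there are explicit, efficiently decodable codes with $R+\delta\ge1-\epsilon$ (see Theorem~\ref{thm:linear}).}
\medskip

When $m$ grows, we can still make the field size independent of $m$, at the price of a factor of two in the distance.

\medskip\noindent
{\bf Theorem C (Informal):} {\em Fix $R$ and $\epsilon>0$. For all $m\ge3$ and $d$ with $m+d$ large, and every power of four $q\ge Cd^2$, there are explicit, efficiently decodable codes with $R+2\delta\ge1-\epsilon$ (see Theorem~\ref{thm:ag}).}
\medskip

We do not settle the case $m=2$ over fields of polynomial size. We prove the following instead.

\medskip\noindent
{\bf Theorem D (Informal):} {\em For $m=2$ there are explicit, efficiently decodable codes with $\delta\ge1-\sqrt R-o(1)$ over fields of size $O(d)$. For every $m$, including $m=2$, there are explicit, efficiently decodable codes that meet the Singleton bound exactly, over fields of size $2^{\poly(n)}$ (see Theorems~\ref{thm:plane} and~\ref{thm:mds}).}
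\medskip

For comparison, \eqref{eq:kks} gives $\delta\ge(1-\sqrt R)^2$ when $m=2$.

\subsubsection{Curves of nearly maximal rank}

We place the evaluation points on a rational curve. If the curve has degree $D$, a polynomial of degree $d$ restricts to a univariate polynomial of degree at most $dD$. The restriction map must be injective, which forces $dD\ge k-1$. If it is injective and $dD=(1+o(1))k$, then the code nearly meets the Singleton bound. The task is to find such a curve without randomness.

We start with one explicit curve of small degree $e$, which imposes about $ed$ linear conditions on polynomials. We then look for about $k/(ed)$ images of it under $\mathrm{GL}_{m+1}$ that together impose all $k$ conditions. Adding images greedily is wasteful when the surviving polynomials have special structure, such as a common factor. We use a local search instead. If each new image keeps adding the same number of conditions, then the surviving polynomials are confined to a $\mathrm{GL}_{m+1}$-invariant subspace on which the small curve imposes only that many conditions. Invariant subspaces are rigid enough that we can rule this out, in any characteristic. Finally, a one-parameter deformation joins the images into a single rational curve.

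\subsubsection{Reducing the field size}

For Theorem B we apply the construction only at a \emph{constant} degree $d_0$. We then take the preimage of the curve under $(y_1,\dots,y_m)\mapsto(\phi(y_1),\dots,\phi(y_m))$, where $\phi$ is an additive polynomial of degree $s\approx d/d_0$. The number of monomials, the number of points and the bound on the number of zeros all scale by about $s^m$, while the field size needs to scale only by $s$.

For Theorem C we move our curve onto a curve with many rational points. Over a small field we can only guarantee that the restriction map has a small kernel, and we protect that kernel with a second curve.

\subsubsection{Comparison to CAP and GAP codes}

The codes of~\cite{KKS} retain some advantages. They have closed formulas, they exist over every field of size a little above $d+m$, and GAP codes are locally testable. Our sets are the output of an algorithm, our constants are large, and we prove no locality. What we gain is a tradeoff between rate and distance that does not deteriorate with $m$.

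\subsection{Other Related Work}

The closest earlier construction is due to Guruswami, Jin and Xing~\cite{GJX}, building on Bshouty~\cite{Bsh}. They also substitute functions on a curve for the variables, and they guarantee injectivity by choosing the pole orders from a Sidon set. For $q=\Omega(d^2/\epsilon^2)$ this gives relative distance $1-\epsilon$ and rate $\Omega(\epsilon/d!)$. Klivans and Spielman~\cite{KS} give evaluation sets of size $k^{O(1)}$ over large fields. For constant $d$, Dvir and Shpilka~\cite{DS} give efficiently decodable codes of constant rate, with distance that decays exponentially in $d$. L\'opez, San-Jos\'e and Shalqini~\cite{LSS} recently described the generalized Hamming weights and the duals of CAP codes. We know of no earlier explicit construction with constant rate and distance when $m$ and $d$ both grow.

The \emph{existence} of the curves we need is a theme of classical algebraic geometry. Hirschowitz~\cite{Hir} and Ballico and Ellia~\cite{BE} proved that a general rational curve in $\mathbb P^m$, $m\ge3$, has maximal rank. We do not use these theorems; our contribution is a deterministic construction. Our local search is an algorithmic form of the stationarity argument of \AA dlandsvik~\cite{Adl}, Nenashev~\cite{Nen}, and Blomenhofer and Casarotti~\cite{BC}. The last of these treats generic translates in an irreducible complex representation. We need to find the translates, and in small characteristic our representation is reducible.

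Two problems remain open.
\begin{enumerate}
\item Is there an explicit code with $R+\delta=1-o(1)$ for $m=2$ over fields of polynomial size? Our method cannot give one. A plane curve on which no polynomial of degree $d$ vanishes has degree $D>d$, and then $dD$ is at least about $2k$.
\item Can $R+\delta\ge 1-\epsilon$ be reached explicitly with $q=O(d)$ when $m$ grows, or when $q$ is prime?
\end{enumerate}

\paragraph{Organization:} Section~\ref{sec:prelim} collects notation and four simple tools. Section~\ref{sec:curves} constructs the curves and proves Theorem A. Sections~\ref{sec:linear}, \ref{sec:ag} and~\ref{sec:plane} prove Theorems B, C and D, and can be read in any order.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection*{Notation}

Throughout, $k=\binom{m+d}{m}$, and $V$ is the $k$-dimensional space of forms of degree $d$ in $X_0,\dots,X_m$ over the field at hand. Setting $X_0=1$ identifies $V$ with the $m$-variate polynomials of degree at most $d$. All algorithms are deterministic, and polynomial time means time polynomial in $k$, $n$ and $\log q$.

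\subsection*{Ranks of polynomial matrices}

The first lemma lets us satisfy many rank conditions at once, provided we can satisfy each one separately.

\begin{lemma}[Merging]\label{lem:merge}
Let $A_1,\dots,A_N$ be matrices with at most $h$ columns whose entries are polynomials of degree at most $d$ in variables $\mathbf Y$, over a field with more than $N^2dh$ elements. Given points $\mathbf y_1,\dots,\mathbf y_N$, we can find, by testing at most $N^2dh+1$ points, a point $\mathbf y$ with $\rank A_j(\mathbf y)\ge\rank A_j(\mathbf y_j)$ for all $j$.
\end{lemma}
\begin{proof}
Interpolate a curve $\mathbf y(Z)$ of degree less than $N$ through the given points. For each $j$, some minor of $A_j(\mathbf y(Z))$ of size $\rank A_j(\mathbf y_j)$ is a nonzero polynomial of degree at most $Ndh$. Take a value of $Z$ that is a root of none of these minors.
\end{proof}

\begin{lemma}[Descent]\label{lem:descent}
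Let $A(\mathbf Y)$ be a matrix with $k$ columns whose entries are polynomials of degree at most $d$ over $\F_q$. Given a point $\mathbf y$ over a finite extension $\K$ with $\rank A(\mathbf y)=k$, we can find, by testing $|\K|$ points, a point $\mathbf y'$ over $\F_q$ with $\rank A(\mathbf y')\ge k-dk/q$.
\end{lemma}
\begin{proof}
Write $\mathbf y=\sum_{j=1}^r\omega_j\mathbf y_j$, where $\omega_1,\dots,\omega_r$ is a basis of $\K$ over $\F_q$ and the $\mathbf y_j$ are defined over $\F_q$. The matrix $A(\sum_jZ_j\mathbf y_j)$ has a nonzero $k\times k$ minor $\Delta\in\F_q[Z_1,\dots,Z_r]$, of degree at most $dk$. If the matrix has rank $k-\kappa$ at $\mathbf z\in\F_q^r$, then after constant column operations $\kappa$ columns vanish at $\mathbf z$. So $\Delta$ vanishes there with multiplicity at least $\kappa$. By the multiplicity Schwartz--Zippel lemma~\cite{DKSS}, the average multiplicity of $\Delta$ over $\F_q^r$ is at most $\deg\Delta/q$.
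\end{proof}

\subsection*{Distinct evaluation points}

A parametrized curve may pass through a point several times. In our setting this is automatically rare.

\begin{lemma}\label{lem:distinct}
Let $K\subseteq V$ have codimension $k'$, let $\Omega$ be a finite set, and let $\psi:\Omega\to\F_q^m$. Suppose each $f\in V\setminus K$ vanishes at $\psi(\omega)$ for at most $z$ elements $\omega$, where $z<2(k'-1)$. Then $|\psi(\Omega)|\ge|\Omega|-z$.
\end{lemma}
\begin{proof}
Any $k'-1$ points are zeros of some $f\notin K$. So any $k'-1$ or fewer fibres of $\psi$ have at most $z$ elements in total. Hence fewer than $k'-1$ fibres have size at least two, and these fibres contain at most $z$ elements.
\end{proof}

\subsection*{Function fields and decoding}

Function fields appear only in Sections~\ref{sec:linear} and~\ref{sec:ag}; see~\cite{Sti} for background. For an effective divisor $A$, the space $\LL(A)$ consists of the functions whose poles are bounded by $A$. A nonzero element of $\LL(A)$ has at most $\deg A$ zeros. In genus $\gen$ we have $\dim\LL(A)\ge\deg A+1-\gen$. If $\deg A-a\ge2\gen-1$, then $\LL(A)$ takes all possible values at any $a$ rational places outside the support of $A$. We decode with the standard error-locator algorithm~\cite{Pel}.

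\begin{lemma}\label{lem:decode}
Let $A,B$ be effective divisors, and let $P_1,\dots,P_n$ be distinct rational places outside their supports. Let $\mathcal V\subseteq\LL(A)$ and $\mathcal E\subseteq\LL(B)$ be subspaces, given by the values of spanning sets at the $P_i$. Suppose $\dim\mathcal E>\tau$ and $\deg A+\deg B<n-\tau$. Then any $v\in\mathcal V$ can be recovered in polynomial time from its values at the $P_i$ with at most $\tau$ errors.
\end{lemma}
\begin{proof}
Evaluation is injective on $\LL(A+B)$, so we may compute with vectors of values. Given the received word $(r_i)$, solve for a nonzero $E\in\mathcal E$ and a $Q$ in the span of $\mathcal E\cdot\mathcal V$ with $Q(P_i)=r_iE(P_i)$ for all $i$. A solution exists: let $E$ vanish at the errors and let $Q=Ev$. For any solution, $Q-Ev\in\LL(A+B)$ has at least $n-\tau$ zeros. So $Q=Ev$, and this linear equation determines $v$.
\end{proof}

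\section{Explicit Codes Approaching the Singleton Bound}\label{sec:curves}

\begin{definition}
A \emph{curve of degree at most $D$} is a tuple $\mathbf g=(g_0,\dots,g_m)$ of polynomials in $T$ of degree at most $D$. It is \emph{$d$-faithful} if $f(\mathbf g)\ne0$ for every nonzero $f\in V$.
\end{definition}

Let $\eta=\eta(m,d)=c\,(m+d)^{-1/12}$, where $c$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:curve}
Let $m\ge3$ and $d\ge1$ satisfy $\eta\le1/2$, and let $q>dk$. In polynomial time we can construct a $d$-faithful curve over $\F_q$ of degree at most $D$, where $dD\le(1+\eta)k$.
\end{theorem}

We first deduce the main result from this.

\begin{theorem}\label{thm:main}
Let $m\ge3$ and $d\ge1$ satisfy $\eta\le1/2$, let $n\ge k$, and let $q\ge4dn$. In polynomial time we can construct $S\subseteq\F_q^m$ of size $n$ on which every nonzero polynomial of degree at most $d$ has at most $(1+\eta)k$ zeros. The code $E_{m,d,S}$ can be decoded in polynomial time from fewer than $(n-(1+\eta)k)/2$ errors.
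\end{theorem}
\begin{proof}
Take $\mathbf g$ from Theorem~\ref{thm:curve}. Since $X_0^d$ does not vanish on it, $g_0\neq0$. Take $4n$ elements of $\F_q$, discard the roots of $g_0$, and put $\psi(t)=(g_1(t),\dots,g_m(t))/g_0(t)$ on the rest. For nonzero $f\in V$,
\[
f(1,\psi(t))=g_0(t)^{-d}\cdot f(\mathbf g)(t),
\]
and $f(\mathbf g)$ is a nonzero polynomial of degree at most $dD\le 3k/2$. By Lemma~\ref{lem:distinct} with $K=0$, the map $\psi$ takes at least $4n-D-dD\ge n$ values. Let $S$ consist of $n$ of them, and fix one preimage of each. After scaling its coordinates by $g_0(t)^d$, the code lies in the Reed--Solomon code of degree $dD$. The Berlekamp--Welch algorithm recovers $f(\mathbf g)$, and linear algebra recovers $f$.
\end{proof}

\begin{remark}\label{rem:list}
Fix $R<1$ and let $m+d\to\infty$. The Guruswami--Sudan algorithm~\cite{GS} list decodes these codes from a fraction $1-\sqrt R-o(1)$ of errors. This exceeds $(1-R)/2$, and so it exceeds half the true minimum distance. Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} (see~\cite[Section 1]{HKS} for the statement we use) list decode any Reed--Solomon code of constant rate and dimension $k'$ from $(1+\epsilon)k'$ agreements in time $q^{O_{R,\epsilon}(1)}$, provided the characteristic exceeds $k'$. So for a prime $q=\poly(n)$, our codes are list decodable in polynomial time from a fraction $1-R-\epsilon$ of errors.
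\end{remark}

The rest of this section proves Theorem~\ref{thm:curve}. Put
\[
e=\lfloor(m+d)^{1/12}\rfloor .
\]
Since $\eta\le1/2$ and $c$ is large, we have $e\ge27$. We will use the bound
\begin{equation}\label{eq:kbig}
k\ge(m+d)d^2/27 .
\end{equation}
It follows from $k\ge\binom{m+d}{3}$ when $d\ge3$, and from $k\ge m+d$ when $d\le2$.

We work over the smallest extension $\K$ of $\F_q$ with at least $k^{c'}$ elements, where the absolute constant $c'$ is large enough for all the searches below. Either $\K=\F_q$, or $|\K|\le k^{2c'}$ and $\K$ can be constructed by brute force. Let $p$ be the characteristic.

\subsection{A curve of small degree}

Choose $\theta\in\K^\times$ of multiplicative order greater than $md$. Define a curve $\bm\gamma$ of degree $e$ by
\[
\gamma_0=\prod_{j=0}^{e-1}(T-\theta^j),\qquad \gamma_i=T^{i-1}\bmod\gamma_0\quad(1\le i\le m).
\]
Let $\pi(f)=f(\bm\gamma)$. This is a linear map from $V$ to a space of dimension $ed+1$.

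A subspace $M\subseteq V$ is \emph{invariant} if, after extending scalars to $\overline\K$, it is preserved by $f\mapsto f\circ\omega$ for all $\omega\in\mathrm{GL}_{m+1}(\overline\K)$. When $p\le d$ there can be many such subspaces. We show that $\pi$ captures a fair share of each of them.

\begin{lemma}\label{lem:slope}
Let $\mu=\frac{k}{(e-3)d}$. Every invariant subspace $M$ satisfies $\dim M\le\mu\dim\pi(M)$.
\end{lemma}

Note that $\mu\ge1$ by~\eqref{eq:kbig}. The proof uses the following consequence of Green's hyperplane restriction theorem~\cite{Gre}, which has a short direct proof.

\begin{claim}\label{clm:green}
Let $M$ be a space of forms of a common degree on $\mathbb P^m$, $m\ge1$, over an algebraically closed field. If the restriction of $M$ to every line has dimension at most $b$, then $\dim M\le\binom{m+b-1}{m}$.
\end{claim}
\begin{proof}
We use induction on $m+b$. The cases $m=1$, $b=0$ and $M=0$ are clear. Otherwise pick a nonzero $f\in M$ and a hyperplane $H=\{\ell=0\}$ on which $f$ is not identically zero. Let $M'=\{f':\ell f'\in M\}$.

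Consider a line that meets $H$ in a single point, at which $f\ne0$. On this line, $\ell M'$ restricts to a proper subspace of the restriction of $M$. So the restriction of $M'$ has dimension at most $b-1$. Such lines are dense among all lines, so the same bound holds on every line. By induction,
\[
\dim M=\dim M|_H+\dim M'\le\binom{m+b-2}{m-1}+\binom{m+b-2}{m}=\binom{m+b-1}{m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slope}]
Assume $M\ne0$. Being invariant under diagonal matrices, $M$ is spanned by monomials. Write $M=\bigoplus_aX_0^{d-a}M_a$, where $M_a$ is spanned by monomials of degree $a$ in $X_1,\dots,X_m$. Let
\[
A=\{a:X_0^{d-a}X_1^a\in M\},\qquad b=|A|.
\]
The restriction of $M$ to the line $X_2=\dots=X_m=0$ has dimension $b$, and by invariance the same holds for every line. So Claim~\ref{clm:green} gives $1\le\dim M\le\binom{m+b-1}{m}$, and $1\le b\le d+1$.

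\medskip\noindent{\bf A lower bound on $\dim\pi(M)$:}
Let $r_a$ be the rank of the map that evaluates $M_a$ at the $e$ points $(\gamma_1,\dots,\gamma_m)(\theta^j)$, $0\le j<e$. Then $\dim\pi(M)\ge\sum_ar_a$. Indeed, choose $r_a$ elements $f\in M_a$ with independent evaluations, for each $a$. In a linear relation among the polynomials $\gamma_0^{d-a}f(\gamma_1,\dots,\gamma_m)$, take the largest $a$ that occurs, divide by $\gamma_0^{d-a}$, and evaluate at the roots of $\gamma_0$. This gives a contradiction.

The monomial $X_1^{\alpha_1}\cdots X_m^{\alpha_m}$ evaluates to $(\theta^{jw})_{j<e}$, where $w=\sum_i(i-1)\alpha_i\le md$ is its \emph{weight}. By the Vandermonde determinant, $r_a$ is the minimum of $e$ and the number of distinct weights in $M_a$.

Let $a\in A$. By invariance $M_a$ contains $X_1^a,\dots,X_m^a$, which have $m$ distinct weights if $a\ge1$. It also contains every monomial of $(X_1+X_2)^a$. These have $\nu(a)$ distinct weights, where $\nu(a)$ is the number of $j$ with $\binom aj\not\equiv0\pmod p$. Call $a\in\{0,\dots,d\}$ \emph{bad} if $a=0$ or $\max(m,\nu(a))<e$, and let $B$ be the number of bad values. For $a\in A$ we have $r_a\ge1$, and $r_a=e$ unless $a$ is bad. Hence
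\[
\dim\pi(M)\ \ge\ \lambda(b):=b+(e-1)\max(b-B,0).
\]

\noindent{\bf Few values are bad:}
If $m\ge e$, then $B=1$. Suppose $m<e$, so that $d\ge e^{12}/2$. By Lucas' theorem, $\nu(a)=\prod_i(a_i+1)$, where the $a_i$ are the base $p$ digits of $a$. There are at most $1+\log_2d$ digits, and $\zeta(2)<2^{3/4}$. Therefore
\[
B\le e^2\sum_{a=0}^d\nu(a)^{-2}\le e^2\zeta(2)^{1+\log_2d}\le2e^2d^{3/4}\le3d/e .
\]
In both cases $B\le\max(1,3d/e)$.

\medskip\noindent{\bf Comparing the bounds:}
The function $\binom{m+b-1}{m}$ is convex in $b\ge1$, and $\lambda$ is positive and linear on each of $[1,B]$ and $[B,d+1]$. So their ratio is largest at one of $b=1$, $b=B$, $b=d+1$. At $b=1$ it is $1$. At $b=d+1$ it is at most $k/(e(d+1-B))\le\mu$. At $b=B\ge2$ we use $m\ge3$ and $e\ge27$ to bound it by
\[
\frac kB\prod_{i=1}^m\frac{B-1+i}{d+i}\le\frac{k(B+1)(B+2)}{d^3}\le\frac{3kB^2}{d^3}\le\frac{27k}{e^2d}\le\mu .\qedhere
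\]
\end{proof}

\subsection{Finding translates by local search}

\begin{lemma}\label{lem:translates}
Let $L=\lfloor\mu\rfloor+ed+3$. In polynomial time we can find $\sigma_1,\dots,\sigma_L\in\mathrm{GL}_{m+1}(\K)$ such that no nonzero $f\in V$ has $f(\sigma_i\bm\gamma)=0$ for all $i$.
\end{lemma}

We set up some notation for the proof. For a tuple $\bm\sigma$ of matrices, let
\[
K(\bm\sigma)=\{f\in V:f(\sigma_i\bm\gamma)=0\text{ for all }i\},\qquad
\rk\bm\sigma=k-\dim K(\bm\sigma),\qquad U(\bm\sigma)=\pi(K(\bm\sigma)).
\]
Appending the identity matrix $I$ gives
\begin{equation}\label{eq:append}
\rk(\bm\sigma,I)=\rk\bm\sigma+\dim U(\bm\sigma).
\end{equation}
For an invertible $\omega$, the \emph{translate} $\omega^{-1}\bm\sigma=(\omega^{-1}\sigma_i)_i$ has $K(\omega^{-1}\bm\sigma)=\{f\circ\omega:f\in K(\bm\sigma)\}$. So translating and reordering both preserve the rank. For two tuples $\bm\alpha,\bm\beta$, let $\Phi(\bm\alpha,\bm\beta)$ be the rank of the linear map
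\[
V\oplus V\ni(f,f')\longmapsto\big((f(\alpha_i\bm\gamma))_i,\ (f'(\beta_i\bm\gamma))_i,\ \pi(f+f')\big).
\]
Then
\begin{equation}\label{eq:Phi}
\Phi(\bm\alpha,\bm\beta)=\rk\bm\alpha+\rk\bm\beta+\dim\big(U(\bm\alpha)+U(\bm\beta)\big).
\end{equation}

Both $\rk$ and $\Phi$ are ranks of matrices with at most $2k$ columns, whose entries have degree at most $d$ in the entries of the tuples. So if we have polynomially many lower bounds on such ranks, and we know a witness for each one, Lemma~\ref{lem:merge} gives a single tuple that satisfies them all. Whenever we merge, we also require every matrix in the tuple to be invertible, which is one more family of rank conditions.

\begin{proof}[Proof of Lemma~\ref{lem:translates}]
The algorithm maintains a tuple $(\sigma_1,\dots,\sigma_L)$ of invertible matrices, initially all equal to $I$. Let $\rho_j=\rk(\sigma_1,\dots,\sigma_j)$. An \emph{improvement} is a tuple of some length $j\le L$ with rank greater than $\rho_j$. Merging an improvement with the current tuple increases $\rho_j$ and decreases none of the other $\rho_i$. This can happen at most $kL$ times. It is therefore enough to find an improvement in polynomial time whenever $\rho_L<k$.

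The increments $b_j=\rho_{j+1}-\rho_j$ are integers in $[0,ed+1]$. The $ed+3$ increments with $\lfloor\mu\rfloor\le j\le L-1$ cannot be strictly decreasing. So we can fix $r$ with
\[
\lfloor\mu\rfloor\le r\le L-2\qquad\text{and}\qquad b_{r+1}\ge b_r=:b .
\]

\noindent{\bf Step 1: a large invariant subspace.}
By merging, find a tuple $\bm\tau=(\tau_1,\dots,\tau_{r+1})$ of rank at least $\rho_{r+1}$ such that each tuple $\bm\tau_{-i}$, obtained by deleting $\tau_i$, has rank at least $\rho_r$. Prefixes of the current tuple are witnesses for these conditions. If any of the inequalities is strict we have an improvement, so assume they are all equalities.

Let $K_i=K(\bm\tau_{-i})$, which is nonzero since $\rho_r<k$. Let $M$ be the smallest invariant subspace containing all the $K_i$. The map $f\mapsto(f(\tau_j\bm\gamma))_j$ sends $K_i$ onto a $b$-dimensional subspace of the $i$th component. Hence $\dim M\ge(r+1)b$. Since $r+1>\mu$ and $M\ne0$, Lemma~\ref{lem:slope} gives
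\[
\dim\pi(M)>b .
\]

We can compute a basis of $M$ in which each member is given as $f\circ\omega$, with $f$ in some $K_i$ and $\omega$ invertible. To do this, start from bases of the $K_i$ and apply elementary matrices until the span stops growing. The elementary matrices (row additions and row scalings) come in one-parameter families, on which $f\circ\omega$ is a polynomial of degree at most $d$ in the parameter. So it suffices to use $d+1$ nonzero values of the parameter, and the resulting span is invariant.

\medskip\noindent{\bf Step 2: two tuples that disagree.}
Let $\bm\alpha=\tau_1^{-1}\bm\tau_{-1}$. Then $\rk\bm\alpha=\rho_r$ and $\rk(\bm\alpha,I)=\rho_{r+1}$, so $\dim U(\bm\alpha)=b$ by~\eqref{eq:append}. Some member $f\circ\omega$ of our basis of $M$, say with $f\in K_i$, has $\pi(f\circ\omega)\notin U(\bm\alpha)$. Let $\bm\beta=\omega^{-1}\bm\tau_{-i}$. Then $\rk\bm\beta=\rho_r$ and $U(\bm\beta)\not\subseteq U(\bm\alpha)$. By~\eqref{eq:Phi}, $\Phi(\bm\alpha,\bm\beta)>2\rho_r+b$.

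\medskip\noindent{\bf Step 3: sliding a window.}
By merging, find a sequence of $2r$ matrices with the following properties.
\begin{enumerate}
\item Its two halves $\bm\alpha',\bm\beta'$ satisfy $\Phi(\bm\alpha',\bm\beta')>2\rho_r+b$.
\item Every window $W$ of $j\in\{r,r+1\}$ consecutive terms has $\rk W\ge\rho_j$ and $\rk(W,I)\ge\rho_{j+1}$.
\end{enumerate}
Step 2 provides a witness for the first property. For each window, $W=\sigma_{j+1}^{-1}(\sigma_1,\dots,\sigma_j)$ is a witness for the second.

We claim that one of the tuples $W$ or $(W,I)$ is an improvement. Suppose not. Then all the inequalities in the second property are equalities, and $\dim U(W)=b_j$ for each window of length $j$. If a window $W^+$ of length $r+1$ contains a window $W$ of length $r$, then $U(W^+)\subseteq U(W)$. Since $b_{r+1}\ge b_r$, these two spaces are equal. Sliding from the first half of the sequence to the second, we get $U(\bm\alpha')=U(\bm\beta')$. By~\eqref{eq:Phi}, $\Phi(\bm\alpha',\bm\beta')=2\rho_r+b$, which contradicts the first property.
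\end{proof}

\subsection{Joining the translates into one curve}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Let $\bm\gamma^{(i)}=\sigma_i\bm\gamma$ be the $L$ curves from Lemma~\ref{lem:translates}. Choose distinct $a_1,\dots,a_L\in\K$, and for a new variable $Z$ put
\[
\mathbf h_Z(T)=\sum_{i=1}^L\frac1{T-a_i}\,\bm\gamma^{(i)}\!\left(\frac Z{T-a_i}\right).
\]
We claim that no nonzero form of degree $d$ over $\K(Z)$ vanishes on $\mathbf h_Z$. Suppose $f_Z$ does. After scaling, we may assume that its coefficients lie in $\K[Z]$ and that its value $f_0$ at $Z=0$ is nonzero. Substitute $T=a_i+Z/Y$, for another variable $Y$. All summands except the $i$th are regular at $Z=0$, so
\[
Z\,\mathbf h_Z(a_i+Z/Y)=Y\bm\gamma^{(i)}(Y)+O(Z).
\]
By homogeneity, $f_0(\bm\gamma^{(i)})=0$. This holds for every $i$, which contradicts Lemma~\ref{lem:translates}.

Multiply $\mathbf h_Z$ by $\prod_i(T-a_i)^{e+1}$. The result is a $d$-faithful curve over $\K(Z)$, of degree at most $D=(e+1)L$ in $T$ and at most $e$ in $Z$. The matrix of the restriction map has a nonzero $k\times k$ minor of degree at most $edk$ in $Z$. So among any $edk+1$ values of $Z$ we find one that gives a $d$-faithful curve over $\K$. By~\eqref{eq:kbig},
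\[
dD\le\frac{e+1}{e-3}\,k+d(e+1)(ed+3)=\big(1+O(1/e)\big)k\le(1+\eta)k .
\]
If $\K\ne\F_q$, apply Lemma~\ref{lem:descent} to the matrix of $f\mapsto f(\mathbf g)$, whose entries have degree $d$ in the coefficients of $\mathbf g$. This gives a curve over $\F_q$ whose kernel has dimension at most $dk/q<1$.
\end{proof}

\section{Fields of Size Linear in the Degree}\label{sec:linear}

\begin{theorem}\label{thm:linear}
For every $m\ge3$, prime $p$, $R\in(0,1)$ and $\epsilon>0$, there is a constant $C$ with the following property. Let $d\ge C$, and let $q\ge Cd$ be a power of $p$. In polynomial time we can construct $S\subseteq\F_q^m$ of size $n=\lceil k/R\rceil$ such that $E_{m,d,S}$ has relative distance at least $1-R-\epsilon$. The code can be decoded in polynomial time from a fraction less than $(1-R-\epsilon)/2$ of errors.
\end{theorem}

We need a classical fact about additive polynomials.

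\begin{lemma}\label{lem:additive}
Let $U\subseteq\F_q$ be an $\F_p$-subspace and let $s=q/|U|$. There is a monic additive polynomial $\phi\in\F_q[X]$ of degree $s$ such that $\phi(X)=u$ has $s$ distinct solutions in $\F_q$ for every $u\in U$.
\end{lemma}
\begin{proof}
The polynomial $\chi=\prod_{u\in U}(X-u)$ is additive. Its image $W=\chi(\F_q)$ is a subspace of size $s$, so $\phi=\prod_{w\in W}(X-w)$ is additive too. Comparing roots and degrees gives $\phi\circ\chi=X^q-X$. Hence $(\chi\circ\phi)\circ\chi=\chi(X^q-X)=\chi^q-\chi$, and so $\chi\circ\phi=X^q-X$. Thus $\phi$ maps $\F_q$ into $U$. Each fibre has at most $s$ elements, so each has exactly $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
If $q\ge4dn$ we use Theorem~\ref{thm:main}. So assume $q<4dn$; we can then afford exhaustive search over $\F_q$. Let $\xi>0$ be a constant that is small compared with $\epsilon$. The constants in $O(\xi)$ below are absolute.

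\medskip\noindent{\bf Parameters:}
Let $d_*$ be a constant that is large in terms of $m$ and $\xi$. Let $s$ be the largest power of $p$ with $s\le d/d_*$, and put
\[
d_0=\lceil d/s\rceil\in[d_*,pd_*],\qquad k_0=\binom{m+d_0}{m},\qquad n_0=\lceil n/s^m\rceil .
\]
Since $d^m/m!\le k\le (d+m)^m/m!$ and $d_0^m/m!\le k_0\le(d_0+m)^m/m!$, we have $s^mk_0=(1\pm O(\xi))k$. In particular $d_0$, $k_0$ and $n_0$ are bounded independently of $d$. We choose $C$ large in terms of these bounds.

\medskip\noindent{\bf A curve of constant degree:}
Theorem~\ref{thm:curve} gives a $d_0$-faithful curve $\mathbf g$ over $\F_q$ of degree at most $D_0$, with $d_0D_0\le(1+\xi)k_0$. Choose distinct $\beta_1,\dots,\beta_m\in\F_q$ that are not roots of $g_0$, and put
\[
u_i(T)=\frac{g_i(T)}{g_0(T)}+\frac z{T-\beta_i}\qquad(1\le i\le m).
\]
When $z=0$, no nonzero polynomial of degree at most $d_0$ vanishes on $\mathbf u=(u_1,\dots,u_m)$. By considering a minor, the same holds for all but at most $d_0k_0$ values of $z$. Fix a nonzero such value. Then $u_i$ has a simple pole at $\beta_i$, and $u_j$ is regular there for $j\ne i$.

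The poles of all the $u_i$ are bounded by a single divisor of degree at most $D_1=D_0+m$, and $d_0D_1\le(1+2\xi)k_0$ because $d_*$ is large. By Lemma~\ref{lem:distinct}, applied in degree $d_0$, we can choose $t_1,\dots,t_{n_0}\in\F_q$, none of them a pole, such that the points $\mathbf u(t_j)$ are distinct.

\medskip\noindent{\bf The evaluation set:}
We have $q/s\ge C\ge p^{mn_0}$. So there is an $\F_p$-subspace $U$ of size $q/s$ that contains all the $u_i(t_j)$. Take $\phi$ from Lemma~\ref{lem:additive}. The set
\[
\left\{\mathbf y\in\F_q^m:(\phi(y_1),\dots,\phi(y_m))=\mathbf u(t_j)\text{ for some }j\right\}
\]
has $s^mn_0\ge n$ points. Let $S$ consist of $n$ of them.

\medskip\noindent{\bf Distance:}
Let $F$ be obtained from $\F_q(T)$ by adjoining elements $Y_i$ with $\phi(Y_i)=u_i$. The derivative of $\phi$ is a nonzero constant, so adjoining $Y_j$ is unramified wherever $u_j$ is regular. Hence $u_i$ still has a simple pole above $\beta_i$ in $\F_q(T,Y_1,\dots,Y_{i-1})$. There $Y_i$ must have valuation $-1/s$, so adjoining $Y_i$ is an extension of degree $s$. It follows that $[F:\F_q(T)]=s^m$, and that the monomials $\mathbf Y^\alpha$ with $\alpha\in\{0,\dots,s-1\}^m$ form a basis. Each place $T=t_j$ splits completely. So the points of $S$ are the values of $\mathbf Y$ at $n$ distinct rational places of $F$.

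Let $f$ be a nonzero polynomial of degree at most $d$. The polynomials $\prod_iX_i^{\alpha_i}\phi(X_i)^{j_i}$, with $0\le\alpha_i<s$, have leading monomials $\prod_iX_i^{\alpha_i+sj_i}$. So we can write
\[
f=\sum_\alpha\mathbf X^\alpha f_\alpha\big(\phi(X_1),\dots,\phi(X_m)\big),\qquad\deg f_\alpha\le d/s\le d_0 .
\]
Some $f_\alpha$ is nonzero, and then $f_\alpha(\mathbf u)\ne0$. Therefore $f(\mathbf Y)=\sum_\alpha\mathbf Y^\alpha f_\alpha(\mathbf u)$ is a nonzero element of $F$.

Let $H$ be the smallest divisor of $F$ that bounds the poles of all the $Y_i$. In $F$, the pole divisor of $u_i$ is $s$ times that of $Y_i$. So $s\deg H\le s^mD_1$. Now $f(\mathbf Y)\in\LL(dH)$, and its number of zeros is at most
\[
d\deg H\le s^md_0D_1\le(1+O(\xi))k .
\]
Since $k\le Rn$, the relative distance is at least $1-R-O(\xi)$.

\medskip\noindent{\bf Decoding:}
To correct $\tau$ errors, let $\mathcal E$ be spanned by the functions $T^j\mathbf Y^\alpha$ with $0\le j\le\tau/s^m$ and $\alpha\in\{0,\dots,s-1\}^m$. Its dimension exceeds $\tau$. Its poles are bounded by a divisor of degree at most
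\[
\tau+ms\deg H\le\tau+ms^mD_1\le\tau+O(\xi)k,
\]
where we used $m/d_0\le\xi$. Lemma~\ref{lem:decode} recovers $f(\mathbf Y)$, and hence $f$, as long as $2\tau<n-(1+O(\xi))k$.
\end{proof}

\section{Field Size Independent of the Number of Variables}\label{sec:ag}

\begin{theorem}\label{thm:ag}
For every $R\in(0,1)$ and $\epsilon>0$, there is a constant $C$ with the following property. Let $m\ge3$ and $d\ge1$ satisfy $m+d\ge C$, and let $q\ge Cd^2$ be a power of $4$. In polynomial time we can construct $S\subseteq\F_q^m$ of size $n=\lceil k/R\rceil$ such that $E_{m,d,S}$ has relative distance at least $\delta_0=(1-R-\epsilon)/2$. The code can be decoded in polynomial time from a fraction less than $\delta_0/2$ of errors.
\end{theorem}

We use a known family of curves, refined so that it has a member of every size.

\begin{lemma}\label{lem:tower}
Let $q=\ell^2$ be a power of $4$ and let $N\ge1$. There is a function field over $\F_q$ of genus $\gen\le5N/\ell$ with distinct rational places $P_\infty,P_1,\dots,P_N$. For each $s<N$, the values at $P_1,\dots,P_N$ of a basis of $\LL_s=\LL(sP_\infty)$ can be computed in time $\poly(N,q)$.
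\end{lemma}
\begin{proof}
The Garcia--Stichtenoth tower~\cite{GaS} is given by $F_i=\F_q(x_1,\dots,x_i)$, where $x_{j+1}^\ell+x_{j+1}=x_j^\ell/(x_j^{\ell-1}+1)$. The field $F_i$ has genus at most $\ell^i$. It has $N_i=\ell^i(\ell-1)$ rational places that split completely in the tower, and the pole $P_\infty$ of $x_1$ is totally ramified. The corresponding one-point codes can be constructed in polynomial time~\cite{SAKSD}.

If $N\le N_1$, use the rational function field. Otherwise $N_i<N\le N_{i+1}$ for some $i$. The extension $F_{i+1}/F_i$ is Galois, and its group consists of $\ell$ translations of $x_{i+1}$. Since $\ell$ is a power of $2$, there is a subgroup whose order $h$ satisfies $N\le N_{i+1}/h<2N$. Its fixed field has $N_{i+1}/h$ rational places below the split ones. By the Hurwitz formula its genus is at most $\ell^{i+1}/h+1\le5N/\ell$. Its space $\LL_s$ consists of the invariant elements of $\LL(shP_\infty)\subseteq F_{i+1}$. Since $sh<N_{i+1}$, these are the functions whose values are constant on orbits of the split places, and we find them by linear algebra.
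\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ag}]
As before we may assume $q<4dn$, and we fix a small constant $\xi>0$. Apply Lemma~\ref{lem:tower} with $N=10n$. For $C$ large we have
\[
\eta\le\xi,\qquad d\le\xi k,\qquad d^2/q\le\xi,\qquad d\gen\le\xi k .
\]
Every function we compute with has pole order less than $N$, so it is determined by its values.

\medskip\noindent{\bf The first curve:}
Let $\K$ be the smallest extension of $\F_q$ with more than $2k^2$ elements. Theorem~\ref{thm:curve} gives a $d$-faithful curve $\mathbf g=\sum_{j=0}^D\mathbf v_jT^j$ over $\K$ with $dD\le(1+\xi)k$. Let $D'=D+2\gen$, so that $dD'\le(1+3\xi)k$.

For $0\le j\le D$, choose $h_j\in\LL_{2\gen+j}\setminus\LL_{2\gen+j-1}$. For $j=1,2,\dots$ in turn, scale $h_{j+1}$ so that $h_{j+1}h_0-h_jh_1\in\LL_{4\gen+j}$. Then $w=h_0/h_1$ is a uniformizer at $P_\infty$, and $h_j/h_0=w^{-j}(1+O(w))$. Put $\mathbf G_Z=\sum_j\mathbf v_jZ^jh_j$. Expanding in $w$ and substituting $w=Z/T$ turns $\mathbf G_Z/h_0$ into $\mathbf g(T)+O(Z)$. As in the proof of Theorem~\ref{thm:curve}, it follows that no nonzero form of degree $d$ over $\K(Z)$ vanishes on $\mathbf G_Z$.

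The matrix of $f\mapsto(f(\mathbf G_Z)(P_i))_i$ thus has a nonzero $k\times k$ minor, of degree at most $dDk\le2k^2$ in $Z$. Fix a value of $Z$ in $\K$ that is not a root, and apply Lemma~\ref{lem:descent}. We obtain $\mathbf G\in\LL_{D'}^{m+1}$, defined over $\F_q$, such that
\[
K=\{f\in V:f(\mathbf G)=0\}\quad\text{has dimension}\quad\kappa\le dk/q\le\xi k/d .
\]
After permuting the variables we may assume $G_0\ne0$. By Lemma~\ref{lem:distinct}, the map $(G_1,\dots,G_m)/G_0$ takes at least $N-D'-dD'\ge n$ values on the places $P_i$ where $G_0\ne0$. Each $f\notin K$ vanishes on at most $(1+3\xi)k$ of these values. If $K=0$, let $S$ consist of $n$ of them. Otherwise let $S_1$ consist of $\lceil(n+k)/2\rceil$ of them, and continue.

\medskip\noindent{\bf The second curve:}
Since $q>d$, a combinatorial simplex is an explicit set of $k$ points of $\F_q^m$ on which no nonzero $f\in V$ vanishes identically~\cite{KKS}. By linear algebra, select from it points $\mathbf x_1,\dots,\mathbf x_\kappa$ on which no nonzero $f\in K$ vanishes identically. Let $s=\kappa+2\gen+1$, so that $ds\le4\xi k$. Consider the affine space of all $\mathbf H\in\LL_s^m$ with $\mathbf H(P_i)=\mathbf x_i$ for $i\le\kappa$. For any such $\mathbf H$ and any nonzero $f\in K$, the function $f(1,\mathbf H)\in\LL_{ds}$ is nonzero. So it has at most $4\xi k$ zeros.

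We choose $\mathbf H$ so that it takes many distinct values. The space $\LL_s$ takes all values at any $\kappa+2$ of the places. So a random $\mathbf H$ takes the same value at two given places among $P_{\kappa+1},\dots,P_{\kappa+3n}$ with probability $q^{-m}$. Since $k\le(2d)^m$ and $C$ is large, we have $q^m\ge5n$. The expected number of such pairs is therefore at most $n$. We find an $\mathbf H$ that achieves this bound by the method of conditional expectations, fixing one coefficient at a time; each conditional probability is a rank computation.

This $\mathbf H$ takes at least $2n$ distinct values. A nonzero $f\in K$ vanishes on all of $S_1$, so at most $4\xi k\le n$ of these values lie in $S_1$. Let $S_2$ consist of $n-|S_1|$ of the others, and put $S=S_1\cup S_2$.

\medskip\noindent{\bf Distance and decoding:}
A polynomial $f\notin K$ is nonzero on at least $|S_1|-(1+3\xi)k$ points of $S_1$. A nonzero $f\in K$ is nonzero on at least $|S_2|-4\xi k$ points of $S_2$. Both numbers are at least $(n-k)/2-O(\xi)k$.

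Suppose there are $\tau$ errors, with $2\tau<(n-k)/2-O(\xi)k$. We use Lemma~\ref{lem:decode} with $\mathcal E=\LL_{\tau+\gen}$. On $S_1$ (or on $S$, if $K=0$), after scaling the symbols by $G_0^d$, it recovers $f(\mathbf G)$. This determines $f$ modulo $K$. We subtract a representative of this class, and apply the lemma again on $S_2$ to recover the remaining element of $K$.
\end{proof}

\section{The Bivariate Case}\label{sec:plane}

\subsection{Small fields}

For $m=2$ a curve alone loses a factor of two. We can win some of it back by evaluating at the double points of the curve, since each zero there counts twice. Couvreur and Duursma~\cite{CD} use a similar Frobenius parametrization for codes on elliptic quadrics. Our points are the irreducible monic quadratics; the quadratics with two distinct roots in $\F_q$ give a GAP code.

\begin{theorem}\label{thm:plane}
Let $d\le q-2$ and $S=\{(t+t^q,\,t^{q+1}):t\in\F_{q^2}\setminus\F_q\}\subseteq\F_q^2$. Then $n=q(q-1)/2$, and $E_{2,d,S}$ has distance at least $\Delta=n-d(q+1)/2$. In particular,
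\[
\delta\ge1-\frac{q+1}{q-1}\sqrt R .
\]
The code can be decoded in polynomial time from fewer than $\Delta/2$ errors.
\end{theorem}
\begin{proof}
Each point of $S$ comes from exactly two conjugate values of $t$. Under the substitution $(X_1,X_2)=(T+T^q,T^{q+1})$, the monomial $X_1^iX_2^j$ acquires degree $q(i+j)+j$. These degrees are distinct for $i+j\le d<q$. So a nonzero $f$ becomes a nonzero polynomial of degree at most $d(q+1)$, and each zero of $f$ in $S$ gives two roots. The bound on $\delta$ follows because $R=\frac{(d+1)(d+2)}{q(q-1)}\ge(d/q)^2$. To decode, repeat each symbol twice and run a Reed--Solomon decoder over $\F_{q^2}$.
\end{proof}

\subsection{Meeting the Singleton bound over large fields}

Over a very large field it is easy to write down points that behave generically. The content of the next theorem is that one can also decode.

\begin{theorem}\label{thm:mds}
Let $m,d\ge1$ and $n\ge k$. In time $\poly(n)$ we can construct a field $\F_q$ with $\log q=\poly(n)$, and a set $S\subseteq\F_q^m$ of size $n$, such that $E_{m,d,S}$ has distance exactly $n-k+1$. The code can be decoded in time $\poly(n)$ from $\lfloor(n-k)/2\rfloor$ errors.
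\end{theorem}
\begin{proof}
Choose positive integers $a_1=1,a_2,\dots,a_m\le k^2$ such that the $k$ monomials of degree at most $d$ become distinct powers of $T$ under $X_i=T^{a_i}$. A greedy choice works, since at each step a pair of monomials excludes at most one value. The resulting exponents are at most $h=dk^2$. Let $p$ be the first prime above $\max(h,n)$. Construct $\F_q=\F_p(\theta)$ of degree $nkh+1$ over $\F_p$, using Shoup's algorithm~\cite{Sho}. Put
\[
S=\left\{\big((1+i\theta)^{a_1},\dots,(1+i\theta)^{a_m}\big):1\le i\le n\right\}.
\]

\noindent{\bf Distance:}
Consider the $k\times k$ matrix $\big(\binom aj\big)$, where $a$ runs over the exponents and $0\le j<k$. Its determinant is a Vandermonde determinant divided by a product of factorials, so it is nonzero modulo $p$. Hence the $\F_p$-span of the powers $T^a$ has a basis $Q_0,\dots,Q_{k-1}$ with $Q_j(1+Y)=Y^j+O(Y^k)$. Define a $k\times n$ matrix $B$ over $\F_p[Z]$ by
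\[
B_{j,i}=Z^{-j}Q_j(1+iZ)=i^j+O(Z).
\]
Then $B(\theta)$ generates our code, and $B(0)$ generates a Reed--Solomon code. Each $k\times k$ minor of $B$ has a nonzero constant term and degree at most $kh$, so it is nonzero at $\theta$. This gives distance $n-k+1$.

\medskip\noindent{\bf Decoding over $\F_p(Z)$:}
Let $\mathcal C$ be the row space of $B$ over $\F_p(Z)$. Suppose $\mathbf w\in\F_p[Z]^n$ equals $\mathbf uB+\mathbf e$, where $\mathbf u$ and $\mathbf e$ are over $\F_p(Z)$ and $\mathbf e$ has weight at most $(n-k)/2$. We show how to find the support of $\mathbf e$.

Solving for $\mathbf u$ from $k$ error-free positions shows that $\mathbf u$ and $\mathbf e$ are power series in $Z$. It also shows that each $e_i$ is a polynomial of degree at most $\deg\mathbf w+kh$ divided by a minor of $B$. Reed--Solomon decoding of $\mathbf w(0)$ gives $\mathbf u(0)$ and $\mathbf e(0)$. Replace $\mathbf w$ by $(\mathbf w-\mathbf u(0)B-\mathbf e(0))/Z$ and repeat. After $\deg\mathbf w+kh+1$ rounds, every nonzero $e_i$ has shown a nonzero coefficient.

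\medskip\noindent{\bf Decoding over $\F_q$:}
Let $\mathbf r\in\F_q^n$ be a received word whose errors are at the set of positions $J$, with $|J|\le(n-k)/2$. It is enough to find $J$. By linear algebra over $\F_p$, compute
\[
A=\left\{\mathbf a\in\F_p[Z]^n:\ \deg\mathbf a\le kh,\ \ B\mathbf a=0,\ \ \langle\mathbf a(\theta),\mathbf r\rangle=0\right\}.
\]
Then compute a basis, with polynomial entries, of the space $A^\perp\subseteq\F_p(Z)^n$.

For the analysis, fix a set $J_0$ of $k$ positions outside $J$. For $i\notin J_0$, let $\mathbf a^{(i)}$ be the vector of signed minors that is supported on $J_0\cup\{i\}$ and satisfies $B\mathbf a^{(i)}=0$. Its $i$th entry is nonzero at $\theta$. So $\langle\mathbf a^{(i)}(\theta),\mathbf r\rangle=0$ if and only if $i\notin J$. In particular $\mathbf a^{(i)}\in A$ for $i\notin J\cup J_0$.

Given $\mathbf w\in A^\perp$, subtract the element of $\mathcal C$ that agrees with it on $J_0$. Orthogonality to these $\mathbf a^{(i)}$ shows that the difference is supported in $J$. So we can run the previous decoder on each basis vector of $A^\perp$. We output the union $J'\subseteq J$ of the supports found.

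Suppose $i\in J\setminus J'$. Then $\mathbf a^{(i)}$ is orthogonal to $\mathcal C$ and to all vectors supported in $J'$, and hence to $A^\perp$. So it lies in the $\F_p(Z)$-span of $A$. By Cramer's rule, $\lambda\mathbf a^{(i)}$ is an $\F_p[Z]$-combination of elements of $A$, for some nonzero polynomial $\lambda$ of degree at most $nkh$. Since $\lambda(\theta)\ne0$, we get $\langle\mathbf a^{(i)}(\theta),\mathbf r\rangle=0$, which contradicts $i\in J$. Thus $J'=J$.
\end{proof}

\end{document}
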